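\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\bx}{\mathbf x}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Optimal regularity of stationary 1/2-harmonic maps]{Optimal global regularity and prescribed singular sets for stationary 1/2-harmonic mappings}
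\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a stationary $1/2$-harmonic map $u$ from an $n$-dimensional ball into an arbitrary closed submanifold satisfies $\na^m u\in L^{1/m}$ for every $m\ge1$, with interior bounds in terms of the energy. In particular $u\in W^{1,1}$, and the energy identity holds for weakly convergent sequences. The gradient estimates of Guo--Jiang--Wang--Xiang--Zheng require minimality or a hypothesis on the target; ours require neither. We also show that every exponent is optimal, and that every compact $\HH^{n-1}$-null subset of a hyperplane is the singular set of a stationary $1/2$-harmonic map into a smoothly embedded torus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Since the work of Da Lio and Rivi\`ere \cite{DR1,DR2}, $1/2$-harmonic maps have been studied both as a nonlocal counterpart of harmonic maps and as traces of free boundary minimal surfaces. This paper determines how much integrability stationarity alone imposes on their derivatives, and how large their singular sets can be.

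Let $n\ge2$ and let $N\subset\R^d$ be a smooth closed submanifold with nearest point projection $\pi_N$. For a bounded open set $\Omega\subset\R^n$, let $\widehat H^{1/2}(\Omega,N)$ be the set of measurable maps $u:\R^n\to N$ for which
\[
\mathcal E(u,\Omega)=\frac{\gamma_n}4\iint_{(\R^n\times\R^n)\setminus(\Omega^c\times\Omega^c)}\frac{|u(x)-u(x')|^2}{|x-x'|^{n+1}}\,dx\,dx',\qquad \gamma_n=\pi^{-\frac{n+1}2}\Gamma\big(\tfrac{n+1}2\big),
\]
is finite. A subscript $\Lambda$ indicates that $\mathcal E(u,\Omega)<\Lambda$. The Poisson extension of $u$ to $\R^{n+1}_+$ is denoted by $u^e$.

\begin{definition}
A map $u\in\widehat H^{1/2}(\Omega,N)$ is weakly $1/2$-harmonic if it is critical for $\mathcal E(\cdot,\Omega)$ under the variations $\pi_N(u+t\varphi)$, $\varphi\in C_c^\infty(\Omega,\R^d)$. It is stationary if it is also critical under the variations $u(x+t\psi(x))$, $\psi\in C^\infty_c(\Omega,\R^n)$. Its singular set $\sing(u)$ consists of the points of $\Omega$ having no neighborhood on which $u$ is continuous.
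\end{definition}

A stationary map is smooth off $\sing(u)$, and $\HH^{n-1}(\sing(u))=0$. For minimizers one has $\dim\sing(u)\le n-2$; see \cite{Sch,MS,MPS}. Guo, Jiang, Wang, Xiang and Zheng \cite{G} made this theory quantitative by adapting the method of Naber and Valtorta \cite{NV17}. They call $u$ $(j,\ep)$-symmetric on $D_r(x)$ if the mean of $|u^e-h(\cdot-x)|^2$ over $B_r^+(x)$ is at most $\ep$ for some $0$-homogeneous $h$ that is invariant along a $j$-dimensional subspace of $\R^n$. The stratum $S^j_{\ep,r}(u)$ is the set of $x$ such that $u$ is $(j+1,\ep)$-symmetric on no $D_s(x)$ with $r\le s<1$, and $S^j(u)=\bigcup_\ep\bigcap_rS^j_{\ep,r}(u)$.

\begin{theorem}[{\cite[Theorems 1.3, 1.5, 1.6]{G}}]\label{thm:old}
Let $u\in\widehat H^{1/2}_\Lambda(D_8,N)$ be stationary.
\begin{enumerate}
\item $\Vol(D_r(S^j_{\ep,r}(u))\cap D_1)\le C_\ep r^{n-j}$, and $S^j(u)$ is $j$-rectifiable.
\item If $u$ is minimizing, then $\na u$ is bounded in $L^{2,\infty}(D_1)$.
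\item If $\ell\ge1$ and there is no nonconstant smooth $0$-homogeneous stationary $1/2$-harmonic map $\R^{j+1}\setminus\{0\}\to N$ for $1\le j\le\ell$, then $\na u$ is bounded in $L^{2+\ell,\infty}(D_1)$.
\end{enumerate}
\end{theorem}

Sphere-valued maps of other fractional orders are treated in \cite{HXZ}. The hypothesis in (3) is very restrictive; the map $x/|x|$ shows that every round sphere violates it. Without it, monotonicity and $\ep$-regularity give the weak-type bounds $\na^mu\in L^{1/m,\infty}$. Our first result gives the strong bounds, for all targets and all orders. Derivatives of $u$ are taken pointwise off $\sing(u)$.

\begin{theorem}[Regularity estimates on stationary $1/2$-harmonic maps]\label{thm:A}
For every $m\ge1$ there is $C=C(n,N,\Lambda,m)$ such that every stationary $u\in\widehat H^{1/2}_\Lambda(D_8,N)$ satisfies
\[
\int_{D_1}\sup_{z>0}|\na^mu^e(x,z)|^{1/m}\,dx+\int_{B_1^+}|\na^mu^e|^{2/m}\,d\bx\le C .
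\]
In particular $\int_{D_1}|\na^mu|^{1/m}\le C$, and $\|u^e\|_{W^{2,1}(B_1^+)}+\|u\|_{W^{1,1}(D_1)}\le C(n,N,\Lambda)$.
\end{theorem}

Parts (2) and (3) of Theorem \ref{thm:old} are proved by estimating the inverse of the regularity scale. Theorem \ref{thm:A} cannot be obtained in that way. For the maps $(x_n-i\la)/(x_n+i\la)$ into $\mathbb S^1$, the regularity scale is at most $|x_n|+\la$, so its inverse is unbounded in $L^1$ as $\la\to0$.

For the top stratum we obtain the optimal dependence of $C_\ep$ on $\ep$ in Theorem \ref{thm:old}(1), even after summation over all scales.

\begin{corollary}[Volume of the top stratum]\label{cor:vol}
Let $u$ be as in Theorem \ref{thm:A}, and put $v_\ep(r)=r^{-1}\Vol(D_r(S^{n-1}_{\ep,r}(u))\cap D_1)$. Then, for all $\ep>0$,
\[
\sup_{0<r<1}v_\ep(r)+\int_0^1v_\ep(r)\,\frac{dr}r\le C(n,N,\Lambda)\,\ep^{-1/2},
\]
and the power of $\ep$ cannot be improved.
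\end{corollary}

One might hope that stationary maps are as regular as minimizers. Our second result shows instead that neither the exponents in Theorem \ref{thm:A} nor the estimate $\HH^{n-1}(\sing(u))=0$ can be improved, even for a single map.

\begin{theorem}[Prescribed singular sets]\label{thm:B}
Let $K\subset D_1\cap\{x_n=0\}$ be a nonempty compact set with $\HH^{n-1}(K)=0$. There are a smooth submanifold $N\subset\R^{2n+2}$, diffeomorphic to $\T^{n+1}$, and a stationary $1/2$-harmonic map $u\in\widehat H^{1/2}(D_8,N)$ such that:
\begin{enumerate}
\item $\sing(u)=K$;
\item every tangent map of $u$ is constant, so that $S^{n-1}(u)=\emptyset$;
\item $\na^mu\notin L^q(D_1)$ and $\na^mu^e\notin L^{2q}(B_1^+)$ whenever $m\ge1$ and $q>1/m$.
\end{enumerate}
In particular, $\sing(u)$ can have Hausdorff dimension $n-1$.
\end{theorem}

Finally we prove the energy identity, which is named in \cite{G} as a motivation for that work. Let $u_i\in\widehat H^{1/2}_\Lambda(D_8,N)$ be stationary and converge weakly to $u$. By \cite[Proposition 2.12]{G}, which adapts \cite{Lin}, $u$ is weakly $1/2$-harmonic and, along a subsequence,
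\begin{equation}\label{defect}
|\na u_i^e|^2d\bx\rightharpoonup|\na u^e|^2d\bx+\vartheta\,\HH^{n-1}|_\Sigma
\end{equation}
for an $(n-1)$-rectifiable set $\Sigma\subset D_8$ and a positive density $\vartheta$.

\begin{theorem}[Energy identity]\label{thm:C}
For $\HH^{n-1}$-almost every $x\in\Sigma$ there are finitely many nonconstant smooth $1/2$-harmonic maps $\omega_l:\R\to N$, obtained by blowing up the $u_i$ at points tending to $x$, such that $\vartheta(x)=\sum_l\int_{\R^2_+}|\na\omega_l^e|^2$.
\end{theorem}

We now comment on the proofs and on the closest earlier results, which concern ordinary harmonic maps. For those maps, Lin and Rivi\`ere \cite{LR} deduced the energy identity from a $W^{2,1}$ bound, and we adapt their slicing argument. Naber and Valtorta \cite{NV24} proved the identity for all targets. Very recently Dai, Wang and Wang \cite{DWW} and Li \cite{Li} proved the $W^{2,1}$ bound, using the annular regions of \cite{NV24}. These are interior results and do not cover the free boundary problem solved by $u^e$.

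Theorem \ref{thm:A} is proved without annular regions or Reifenberg theorems. We show that a Jones number of the energy measure is summable over scales to \emph{every} positive power. The main step is a decay lemma whose error is an average over smaller scales, and is absorbed on integration. It is proved by a blow-up in the style of Allard \cite{A72}. The two vector fields combined in \eqref{poh} are also used in \cite{DWW}, and a variance of the energy also appears in \cite{Li}.

Theorem \ref{thm:B} is the counterpart of the counterexample of Jiang, Li and Yu \cite{JLY} to the codimension three conjecture. As in their work, a bubble degenerates to infinite order on $K$, smooth errors are absorbed into the target, and stationarity comes from the nullity of $K$. Their cutoff and their change of metric are not available here, because the extension must be an exactly harmonic function with values in flat space. We use instead a formal expansion, a harmonic version of the Borel--Ritt theorem and a nonlocal equation for the embedding of $N$. Our target depends on $K$ and is only $C^\infty$. We do not decide whether $\dim\sing(u)\le n-2$ holds for spheres or for real analytic targets.

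Section \ref{s2} collects the basic estimates. Section \ref{s3} treats Jones' number, and Section \ref{s4} constructs the degenerating bubble. The main results are proved in Section \ref{s5}.

\textbf{Notations.}
\begin{itemize}
\item We put $k=n-1$ and $r_j=2^{-j}$. Points of $\R^{n+1}$ are written $\bx=(x,z)$, and $\R^n$ is identified with $\{z=0\}$.
\item $B_r$, $B_r^+$ and $D_r$ denote balls of $\R^{n+1}$, their upper halves, and balls of $\R^n$. The set $D_r(A)$ is the $r$-neighborhood of $A$ in $\R^n$.
\item When a hyperplane of $\R^n$ is fixed we write $x=(t,y)\in\R^k\times\R$, $Y=(0,y,z)$ and $\rho=|Y|$.
\item For a vector field $\xi$, $\pa_\xi$ is the derivative along $\xi$. The dot is the real inner product, also on $\C$.
\end{itemize}

\section{Partial regularity and Jones' number}\label{s2}

\subsection{Monotonicity formula and partial regularity}
Write $U=u^e$. It is bounded and harmonic, so $|\na^mU|\le C_mz^{-m}$. Put
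\[
\mu=|\na U|^2d\bx,\qquad \Theta(x,r)=r^{-k}\mu(B_r^+(x)),\qquad T[U]_{ab}=|\na U|^2\delta_{ab}-2\,\pa_aU\cdot\pa_bU .
\]
By \cite[Lemma 2.9, Remark 4.24]{MS}, $u\in\widehat H^{1/2}(\Omega,N)$ is weakly $1/2$-harmonic if and only if
\begin{equation}\label{weak}
\int_{\R^{n+1}_+}\na U\cdot\na\Phi=0
\end{equation}
for all $\Phi\in H^1\cap L^\infty$ with compact support in $\R^{n+1}_+\cup\Omega$ and $\Phi(x,0)\in T_{u(x)}N$ a.e. Where $U$ is smooth up to the boundary, this means $\pa_zU\perp T_uN$. By \cite[Proposition 2.15]{MPS}, such a map is stationary if and only if
\begin{equation}\label{stat}
\int_{\R^{n+1}_+}T[U]:\na\Psi=0
\end{equation}
for all \emph{admissible} $\Psi$. These are the smooth vector fields with compact support in $\R^{n+1}_+\cup\Omega$ whose last component vanishes on $\R^n$. Radial fields give the monotonicity formula
\begin{equation}\label{mono}
\Theta(x,r)-\Theta(x,s)=2\int_{B_r^+(x)\setminus B_s^+(x)}\frac{|(\bx'-x)\cdot\na U|^2}{|\bx'-x|^{k+2}}\,d\bx'.
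\end{equation}

By \cite[Lemma 2.9]{MPS}, $\mu(B_r^+(x))\le C(n)\mathcal E(u,D_{2r}(x))$ if $D_{3r}(x)\subset\Omega$. After enlarging $\Lambda$, the maps of Theorem \ref{thm:A} therefore satisfy
\begin{equation}\label{bound}
\Theta(x,r)\le\Lambda\qquad(x\in D_4,\ 0<r\le1).
\end{equation}
This is the only form of the energy bound that we use. Define a measure on $\R^n$ by $\bar\mu(A)=\mu((A\cap D_3)\times(0,1))$. Using \eqref{bound} for $z<r$ and $|\na U|\le C/z$ for $z>r$, we get
\begin{equation}\label{frost}
\bar\mu(D_r(x))\le Cr^k\quad(x\in D_3,\ r\le\tfrac12),\qquad \bar\mu(D_3)\le C.
\end{equation}

We also need the $\ep$-regularity theorem at a free boundary, together with the usual higher order estimates; see \cite{Sch,GJ} and \cite[Theorem 4.18, Remark 4.24]{MS}.

\begin{theorem}[Partial regularity]\label{epsreg}
There are $\ep_0>0$ and constants $C_m$, depending on $n$ and $N$, with the following property. If $u$ is stationary in $D_r(x)$ and $\Theta(x,r)\le\ep_0$, then $U$ is smooth on $\overline{B^+_{r/2}(x)}$, and $r^m|\na^mU|\le C_m$ there for all $m$.
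\end{theorem}

\subsection{Jones' number of the energy measure}
\begin{definition}
For $x\in\R^n$ and $r>0$ let
\[
\beta(x,r)^2=\min_L\ r^{-k-2}\int_{B_r^+(x)}\dist(\bx',L)^2\,d\mu(\bx'),
\]
where $L$ ranges over the affine $k$-planes contained in $\R^n$.
\end{definition}

Taking $L$ through $x$, and comparing balls, we find
\begin{equation}\label{basic}
\begin{gathered}
\beta(x,r)^2\le\Theta(x,r),\qquad \beta(x,r)\le Cr\sup_{B_r^+(x)}|\na U|,\\
\beta(x,r)^2\le(s/r)^{k+2}\beta(x',s)^2\quad\text{if }D_r(x)\subset D_s(x').
\end{gathered}
\end{equation}
Since $\dist(\bx,L)\ge z$, interior estimates give, for $m\ge1$,
\begin{equation}\label{interior}
|\na^mU(x,z)|\le C_mr^{-m}\beta(x,r)\qquad(r/8\le z\le r/4).
\end{equation}
On a bounded Lipschitz domain $G$ one has $\inf_c\|f-c\|_{L^2}\le C\|\dist(\cdot,\pa G)\na f\|_{L^2}$ by \cite{BS}. Hence
\begin{equation}\label{poinc}
\inf_c\ r^{-n-1}\int_{B_r^+(x)}|U-c|^2\le C\beta(x,r)^2 .
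\end{equation}
Finally, every harmonic function $F$ on $B_1$ satisfies
\begin{equation}\label{harm}
\|F\|_{C^m(B_{3/4})}\le C_m\Big(\int_{B_1}|F|^{1/2}\Big)^2\le C_m\|zF\|_{L^2(B_1)}.
\end{equation}
The first inequality follows from the mean value inequality for small exponents \cite[\S9]{FS}. The second is H\"older's inequality, as $|z|^{-2/3}$ is integrable.

\begin{lemma}\label{linear}
If $u$ is stationary in $D_r(x)$ and $\Theta(x,r)\le\ep_0$, then $r^m|\na^mU|\le C(n,N,m)\beta(x,r)$ on $B^+_{r/4}(x)$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Let $x=0$, $r=1$, $b=\beta(0,1)$ and $c=u(0)$. Interpolating between \eqref{poinc} and Theorem \ref{epsreg} gives $\|U-c\|_{C^m(B^+_{1/2})}\le C_mb^{1/2}$ for all $m$. Let $\Pi\in C_c^\infty(\R^d,\R^d)$ agree with $\pi_N$ near $N$, and let $P=D\Pi(c)$ be the projection onto $T_cN$. On $D_{1/2}$,
\begin{equation}\label{quad}
P^\perp(u-c)=\Pi(u)-\Pi(c)-D\Pi(c)(u-c),\qquad P\pa_zU=(D\Pi(c)-D\Pi(u))\pa_zU .
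\end{equation}
Both right sides are quadratic in $U-c$, hence $O(b)$ in every $C^m$. Multiply them by a cutoff in $C_c^\infty(D_{1/2})$ equal to $1$ on $D_{1/3}$. Let $H$ be the sum of the Poisson potential of the first and the Neumann potential of the second, so that $\|H\|_{C^m(B_1^+)}\le C_mb$. Then $U-c-H$ extends harmonically to $B_{1/3}$, by odd reflection of its $P^\perp$ part and even reflection of its $P$ part. Apply \eqref{harm}, rescaled, to its gradient.
\end{proof}

\section{Estimates of Jones' number}\label{s3}

The aim of this section is the following theorem.

\begin{theorem}[Summability to every power]\label{dini}
Let $u$ be stationary in $D_8$ and satisfy \eqref{bound}. For every $p>0$,
\[
\sum_{j\ge0}\int_{D_{3/2}}\beta(x,r_j)^p\,d\bar\mu(x)\le C(n,N,\Lambda,p).
\]
\end{theorem}

It rests on two lemmas. The first controls the scales at which $\beta$ is not small, and the second treats the others.

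\begin{lemma}\label{fourth}
Under the same assumptions, $\sum_{j\ge2}\int_{D_2}\beta(x,r_j)^4\,d\bar\mu(x)\le C(n,N,\Lambda)$.
\end{lemma}

\begin{lemma}[Decay]\label{decay}
For every $p>0$ there is $\theta=2^{-q}$, $q=q(n,N,p)\in\mathbb N$, with the following property. Given $\Lambda,\eta>0$ there is $\delta>0$ such that, if $u$ is stationary in $D_r(x)$, $\Theta(x,r)\le\Lambda$ and $\beta(x,r)\le\delta$, then
\begin{equation}\label{eq:decay}
\beta(x,\theta r)^p\le\frac12\beta(x,r)^p+\eta\sum_{l\ge1}2^{-lp/2}\,r^{-k}\int_{B^+_{r/2}(x)}\beta(x',2^{-l}r)^p\,d\mu(x',z').
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{dini}]
Take $\varphi\in C_c^\infty(D_2,[0,1])$ equal to $1$ on $D_{3/2}$, and put $I_j=\int\varphi\,\beta(\cdot,r_j)^p\,d\bar\mu$. Then $I_j\le C$. For $x\in D_2$ and $r=r_j$, $j\ge2$, inequality \eqref{eq:decay} holds without the assumption $\beta(x,r)\le\delta$ if we add $\Lambda^{p/2}\delta^{-4}\beta(x,r)^4$ to its right side. Integrate it against $\varphi\,d\bar\mu$. By Fubini's theorem, \eqref{frost}, and the bound $\varphi(x)\le\varphi(x')+Cr_j$ for $|x-x'|<r_j$,
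\[
I_{j+q}\le\frac12I_j+C_1\eta\sum_{l\ge1}2^{-lp/2}(I_{j+l}+r_j)+C\delta^{-4}\int_{D_2}\beta(\cdot,r_j)^4\,d\bar\mu,
\]
with $C_1$ independent of $\eta$. Fix $\eta$ with $C_1\eta\sum_l2^{-lp/2}\le\frac14$, and let $A_J=\sum_{j=2}^JI_j$. Since $|\sum_{j=2}^JI_{j+l}-A_J|\le Cl$, summation over $j$ and Lemma \ref{fourth} give $A_J\le\frac34A_J+C$, with $C$ independent of $J$.
\end{proof}

\subsection{Proof of Lemma \ref{fourth}}
The argument is a codimension one form of the $L^2$ subspace approximation of \cite{NV17}; compare \cite[Section 4]{G}. Put
\[
W(x,r)=r^{-k-2}\int_{B_r^+(x)}|(\bx'-x)\cdot\na U|^2d\bx',\qquad Q(x,r)=r^{-k-2}\int_{B_r^+(x)}z^2\,d\mu .
\]
We claim that for $x\in D_2$ and $r\le\frac14$,
\begin{equation}\label{L2}
\Theta(x,r)\beta(x,r)^2\le CQ(x,2r)+Cr^{-k}\int_{B_r^+(x)}W(x',4r)\,d\mu(x',z').
\end{equation}
Rescale so that $x=0$ and $r=1$. Then $\beta(0,1)^2=b^2+Q(0,1)$, where $b^2=\min_L\int_{B_1^+}\dist(x',L)^2d\mu(x',z')$. For fixed $\bx$ and each component $U^\alpha$, the function $x'\mapsto(\bx-x')\cdot\na U^\alpha(\bx)$ is affine with gradient $-\na_xU^\alpha(\bx)$. Hence
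\[
b^2|\na_xU(\bx)|^2\le\int_{B_1^+}|(\bx-x')\cdot\na U(\bx)|^2\,d\mu(x',z'),
\]
and so $b^2\int_{B_2^+}|\na_xU|^2\le C\int_{B_1^+}W(x',4)\,d\mu$. Next use $\Psi=\psi^2ze_z$ in \eqref{stat}, with $\psi\in C_c^\infty(B_2,[0,1])$ equal to $1$ on $B_1$. This gives
\[
\int\psi^2\big(|\na U|^2-2|\na_xU|^2\big)\le C\int_{B_2^+}z\psi|\na U|^2 .
\]
By Young's inequality, $\Theta(0,1)\le4\int_{B_2^+}|\na_xU|^2+CQ(0,2)$. As $b^2\le\Theta(0,1)\le\Lambda$, \eqref{L2} follows.

Now $\beta^4\le\Theta\beta^2$. Integrating \eqref{L2} and using \eqref{frost},
\[
\int_{D_2}\beta(\cdot,r)^4d\bar\mu\le C\int_{D_3\times(0,2r)}\frac{z^2}{r^2}\,d\mu+C\int_{D_3}W(\cdot,4r)\,d\bar\mu .
\]
Sum over $r=r_j$, $j\ge2$. The first terms add up to at most $C\bar\mu(D_3)$. So do the second, because $\sum_{j\ge0}W(x,r_j)\le C\Lambda$ by \eqref{mono}. \qed

\subsection{Proof of Lemma \ref{decay}}
Let $C_0=C_0(n,N)$ be the larger of the constants found in Steps 1 and 5 below, and choose a dyadic $\theta\le\frac1{64}$ with $(C_0\theta^2)^{p/2}<\frac12$. Suppose that the lemma fails for some $\Lambda$ and $\eta$. After scaling, there are maps $U_i$ that violate \eqref{eq:decay} on balls $B_1^+(x_i)$, with $\mu_i(B_1^+(x_i))\le\Lambda$ and $0<E_i:=\beta_i(x_i,1)^2\to0$. Since $\beta_i(x_i,\theta)^2\le\theta^{-k-2}E_i$, we have
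\begin{equation}\label{growth}
\int_{B^+_{1/2}(x_i)}\beta_i(x',s)^p\,d\mu_i\le Cs^{-p/2}E_i^{p/2}\qquad(s=2^{-l},\ l\ge1).
\end{equation}
We pass to subsequences freely. For a contradiction it suffices to prove
\begin{equation}\label{goal}
\limsup_i\ \beta_i(x_i,\theta)^2/E_i\le C_0\theta^2 .
\end{equation}

\textbf{Step 1} (Normalization). If $\Theta_i(x_i,\frac1{16})\le\ep_0$ along a subsequence, then \eqref{goal} follows from Lemma \ref{linear} and \eqref{basic}. So assume $\Theta_i(x_i,\frac1{16})>\ep_0$. The optimal planes then pass within $\frac1{16}+o(1)$ of $x_i$. After rigid motions of $\R^n$, they all equal $L=\{\rho=0\}$, and $x_i=(0,y_i)$ with $y_i\to y_\infty$, $|y_\infty|\le\frac1{16}$. The half cylinder
\[
\cC=\{|t|<\tfrac14,\ \rho<\tfrac14,\ z\ge0\}
\]
lies in $B_{1/2}\cap B_{1/2}(x_i)$ for large $i$.

Take a radial $\psi\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$, so that $|\pa_\rho\psi|\le C\rho$. With $\Psi=\psi^2Y$, identity \eqref{stat} reads
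\[
\int\psi^2|\na_tU_i|^2=\int\big(2\psi\rho\,\pa_\rho U_i\cdot\pa_{\na\psi}U_i-\psi\rho\,\pa_\rho\psi\,|\na U_i|^2\big).
\]
Young's inequality gives
\begin{equation}\label{tilt}
\int_{\cC}|\na_tU_i|^2\le C\int_{B^+_{3/4}}\rho^2\,d\mu_i\le CE_i .
\end{equation}

\textbf{Step 2} (The limit away from $L$). Let $c_i\in N$ be the value of $u_i$ at a fixed point of $\cC\cap\R^n\setminus L$, and put $V_i=E_i^{-1/2}(U_i-c_i)$. On compact subsets of the connected set $\cC\setminus L$, the energy of $U_i$ is $O(E_i)$. By Lemma \ref{linear} and interior estimates, $V_i$ converges smoothly on such sets to a harmonic function $V$, and
\[
\int_\cC\rho^2|\na V|^2\le1,\qquad\int_\cC|\na_tV|^2\le C .
\]
Let $P$ be the projection onto the tangent space of $N$ at $\lim c_i$. By \eqref{quad}, $P^\perp V=0$ and $P\pa_zV=0$ on $\{z=0\}\setminus L$. By reflection, $V$ is harmonic in the full cylinder minus $L$.

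The angular derivative $G=y\pa_zV-z\pa_yV$ is harmonic off $L$, lies in $L^2$, and has mean zero on each circle around $L$. We claim that it is harmonic across $L$. In proving $\int G\Delta\psi=0$ for a test function $\psi$, we may subtract from $\psi$ its circular means, and so assume $|\psi|\le C\rho$. Cutting $\psi$ off at distance $\ep$ from $L$ then causes an error of at most
\[
C\ep^{-1}\int_{\rho<\ep}|G|\le C\|G\|_{L^2(\rho<\ep)}\to0 .
\]
This proves the claim. Since its circular means vanish, $G=0$ on $L$. Therefore
\begin{equation}\label{angular}
G/\rho\ \text{ is locally bounded}.
\end{equation}

\textbf{Step 3} (The limit on $L$). Let $\chi=\chi_1(\rho/\ep)$ with $\ep<\frac18$. Here $\chi_1$ is smooth and nonincreasing, equals $1$ near $0$, vanishes on $[2,\infty)$, and $\chi_1'<0$ on $[\frac12,1]$. Let $\phi(t)$ be a test function and $\xi(t)\in\R^k$ a test field on $\{|t|<\frac14\}$. Use $\chi\xi$, $\chi\phi ye_y$, $\chi y\xi$ and $\chi\phi e_y$ in \eqref{stat}. For fixed $\ep$, the terms containing $\chi'$, two factors $\na_tU_i$, or both $y$ and $\na_tU_i$ are $O(E_i)$, by \eqref{tilt}. We obtain
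\begin{align}
\int\chi\dv\xi\,d\mu_i&=O(E_i),\label{ia}\\
\int\chi\phi\big(|\na U_i|^2-2|\pa_yU_i|^2\big)&=O(E_i),\label{ib}\\
\int\chi y\dv\xi\,d\mu_i-2\int\chi\,\pa_yU_i\cdot\pa_\xi U_i&=O(E_i),\label{ic}\\
\int\chi\,\pa_yU_i\cdot\pa_{\na\phi}U_i&=O(E_i).\label{id}
\end{align}
The measures $\mu_i$ and $E_i^{-1/2}y\mu_i$ have bounded mass on $\cC$, and their limits are carried by $L$. Write $dt$ for Lebesgue measure on $L$. By \eqref{ia}, $\mu_i\rightharpoonup\kappa\,dt$ for a constant $\kappa$, and $\kappa>0$ by Step 1. By \eqref{ic} with $\xi=\na\phi$, \eqref{id} and Weyl's lemma, $E_i^{-1/2}y\mu_i\rightharpoonup\kappa h\,dt$ with $h$ harmonic. Define a measure $\sigma$ on $L$ by
\[
E_i^{-1}\rho^2\mu_i\rightharpoonup\rho^2|\na V|^2d\bx+\kappa h^2dt+\sigma .
\]
Expanding the square shows that, if continuous functions $g_i(t)$ converge uniformly to $g$, then
\begin{equation}\label{moment}
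E_i^{-1}\big((y-E_i^{1/2}g_i)^2+z^2\big)\mu_i\rightharpoonup\rho^2|\na V|^2d\bx+\kappa(h-g)^2dt+\sigma .
\end{equation}
Taking $g=h$ locally, we see that $\sigma\ge0$. Thus $\sigma$ is the variance of the concentrated energy about the graph of $h$, and $\kappa\int h^2dt\le1$.

We claim that for $\phi\ge0$,
\begin{equation}\label{sub}
\limsup_{\ep\to0}\int_\cC\phi\,|\rho\chi'|\,|\pa_\rho V|^2\le\frac12\int\Delta\phi\,d\sigma .
\end{equation}
First expand the inequality $\int\chi\phi\,|E_i^{-1/2}\na_tU_i+\na h\otimes\pa_yU_i|^2\ge0$. By \eqref{ic} with $\xi=\phi\na h$, the mixed term tends to $-\kappa\int\phi|\na h|^2dt$. By \eqref{ib}, the last term tends to $\frac\kappa2\int\phi|\na h|^2dt$. Hence
\begin{equation}\label{lower}
\liminf_i\frac2{E_i}\int\chi\phi|\na_tU_i|^2\ge\kappa\int\phi|\na h|^2dt=\frac\kappa2\int h^2\Delta\phi\,dt .
\end{equation}
Next, $\Psi=\chi\phi Y-\frac12\rho^2\chi\na\phi$ in \eqref{stat} gives
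\begin{equation}\label{poh}
\begin{aligned}
0=\int\Big(&2\chi\phi|\na_tU_i|^2+\rho\chi'\phi\big(|\na U_i|^2-2|\pa_\rho U_i|^2\big)-\tfrac12\rho^2\chi\Delta\phi\,|\na U_i|^2\\
&+\rho^2\chi'\,\pa_\rho U_i\cdot\pa_{\na\phi}U_i+\rho^2\chi\,\na^2\phi(\na_tU_i,\na_tU_i)\Big).
\end{aligned}
\end{equation}
Divide by $E_i$, let $i\to\infty$, and then let $\ep\to0$. The first term is bounded below by \eqref{lower}. For the second, note that
\[
|\na V|^2-2|\pa_\rho V|^2=|\na_tV|^2+|G/\rho|^2-|\pa_\rho V|^2 .
\]
By \eqref{angular} and $\na_tV\in L^2$, this term equals $\int\phi|\rho\chi'||\pa_\rho V|^2+o(1)$. The third tends to $-\frac12\int\Delta\phi\,(\kappa h^2dt+d\sigma)$. The fourth is at most $C\int_{\cC\cap\{\rho<2\ep\}}\rho|\na V||\na_tV|=o(1)$ in absolute value, and the fifth is $O(\ep^2)$. This proves \eqref{sub}.

In particular $\sigma$ is a subharmonic distribution. It is therefore given by a locally integrable function.

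\textbf{Step 4} (The variance vanishes). Let $t\in L$ and $|t|<\frac14-s$. We first show that
\begin{equation}\label{small}
\sigma(B_s(t))\le s^{k+2}\liminf_i\beta_i(t,s)^2/E_i .
\end{equation}
Pass to a subsequence realizing the lower limit. Write an optimal plane for $B_s^+(t)$ as $\{a_iy=\ell_i,\ z=0\}$, where $\ell_i$ is an affine function on $L$, $a_i\ge0$ and $a_i^2+|\na\ell_i|^2=1$. As $L$ is a competitor, $\int_{B_s^+(t)}\ell_i^2\,d\mu_i\le4E_i$. Since $\mu_i\rightharpoonup\kappa\,dt$ with $\kappa>0$, the coefficients of $\ell_i$ are $O(E_i^{1/2})$, and $a_i\to1$. So we may assume that $g_i=E_i^{-1/2}\ell_i/a_i$ converges. The squared distance to the plane is at least $a_i^2((y-E_i^{1/2}g_i)^2+z^2)$, and \eqref{small} follows from \eqref{moment}.

Now let $s<\frac14$ be dyadic. By \eqref{basic},
\[
\mu_i(B_s^+(t))\,\beta_i(t,s)^p\le C\int_{B_s^+(t)}\beta_i(x',2s)^p\,d\mu_i .
\]
Integrate in $t$, and use \eqref{growth}, \eqref{small} and Fatou's lemma. The result is
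\[
\kappa\int_{|t|<1/4-s}\big(s^{-k}\sigma(B_s(t))\big)^{p/2}dt\le Cs^{p/2}.
\]
Let $s\to0$. By Lebesgue's differentiation theorem and Fatou's lemma, the density of $\sigma$ vanishes almost everywhere. Since $\sigma$ is absolutely continuous by Step 3, $\sigma=0$.

\textbf{Step 5} (Conclusion). By \eqref{sub}, \eqref{angular} and $\na_tV\in L^2$, we now have $\int_{\ep/2<\rho<\ep}|\na V|^2\to0$, locally in $t$. Hence $\int_{\ep/2<\rho<\ep}|\na V|=o(\ep)$. So $\na V$ is locally integrable, and cutting off test functions in this shell shows that it is free of curl and divergence across $L$. Thus $\na V$ is harmonic in the full cylinder. By \eqref{harm} and the bound $\kappa\int h^2dt\le1$,
\[
|\na V|^2+\kappa|\na^2h|^2\le C(n)\qquad\text{on }B_{1/8}.
\]
If $|y_\infty|>2\theta$, the balls $B^+_\theta(x_i)$ stay in a compact subset of $B_{1/8}\setminus L$. Then $|\na U_i|^2\le C(n)E_i$ on them for large $i$, and \eqref{goal} follows from \eqref{basic}. If $|y_\infty|\le2\theta$, let $\ell$ be the first order Taylor polynomial of $h$ at $0$. Using the plane $\{y=E_i^{1/2}\ell(t),\ z=0\}$ and \eqref{moment}, we get
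\[
\limsup_i\frac{\beta_i(x_i,\theta)^2}{E_i}\le\theta^{-k-2}\Big(\int_{B^+_{4\theta}}\rho^2|\na V|^2+\kappa\int_{|t|<4\theta}(h-\ell)^2dt\Big)\le C(n)\theta^2 .
\]
This is \eqref{goal}, and the lemma is proved. \qed

\section{Construction of a degenerating bubble}\label{s4}

Let $\T=\R/2\pi\Z$, $x=(t,y)\in\T^k\times\T$ with $|y|\le\pi$, and $\zeta=y+iz$. Let $K\subset\T^k$ be nonempty, closed and of measure zero, and put $Z=K\times\{0\}$. Choose $g\in C^\infty(\T^k,[0,1])$ with zero set $K$, and put
\[
\la=e^{-1/g},\qquad\varrho=(\la^2+|\zeta|^2)^{1/2},\qquad\omega(s)=\frac{s-i}{s+i},\qquad V_0=\omega(\zeta/\la)=\frac{\zeta-i\la}{\zeta+i\la}.
\]
Then $\la$ is smooth and vanishes to infinite order on $K$, and
\begin{equation}\label{loglam}
|\pa^\alpha\log\la|\le C_{\alpha,\eta}\la^{-\eta}\quad\text{off }K,\qquad\text{for all }\alpha\text{ and all }\eta>0 .
\end{equation}

\begin{proposition}\label{bubble}
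There are a bounded harmonic function $V:\T^n\times(0,\infty)\to\C$ of finite energy, smooth up to the boundary off $Z$, and a map $v_0\in C^\infty(\T^n\setminus Z,\mathbb S^1)$ with the following properties. Let $v$ be the trace of $V$, and put $\tau=\im(\bar v_0\pa_zV)$ and $f=(\pa_zV\cdot\pa_av)_{a=1}^n$ on $\T^n\setminus Z$.
\begin{itemize}
\item[(i)] The functions $v-v_0$, $\tau v_0$ and $f$ extend smoothly to $\T^n$.
\item[(ii)] $\int T[V]:\na\Psi=2\int_{\T^n}f\cdot\Psi$ for all admissible $\Psi$, and $\int_{\T^n}f=0$.
\item[(iii)] $|\na^l(V-V_0)|\le C_l\varrho^{1-l}$ for $|\zeta|\le1$ and $l\ge0$.
\end{itemize}
\end{proposition}

\subsection{Two linear lemmas}
Let $\cS^a$ be the space of smooth functions of $s=y+iz$, on the closed upper half plane or on $\R$, such that $|\na^lG|\le C_{l,\eta}(1+|s|)^{a-l+\eta}$ for all $l\ge0$ and $\eta>0$. Call $G$ \emph{symmetric} if $G(-\bar s)=\overline{G(s)}$. Note that $\omega$ is symmetric and $\omega-1\in\cS^{-1}$.

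\begin{lemma}\label{jacobi}
Let $a\ge1$ be an integer. Let $F\in\cS^{a-2}$ be symmetric, $g_1\in\cS^a(\R)$ real and even, and $g_2\in\cS^{a-1}(\R)$ real and odd. Then there is a symmetric $G\in\cS^a$ with $\Delta G=F$ and
\[
\re(\bar\omega G)=g_1,\qquad\im(\bar\omega\,\pa_zG+\bar G\,\pa_z\omega)=g_2\qquad\text{on }\R .
\]
\end{lemma}

\begin{proof}
We first show that, for an integer $b\ge0$, the Dirichlet problem with right side in $\cS^{b-2}$ and boundary values in $\cS^b$ has a solution in $\cS^b$. Split the data by a dyadic partition of unity into pieces supported in $|s|\le2$ for $j=0$, and in $|s|\sim2^j$ for $j\ge1$. By scaling, the bounded solutions $G_j$ satisfy $|\na^lG_j|\le C2^{j(b+\eta)}(2^j+|s|)^{-l}$. For $j\ge1$, the Taylor polynomial $P_j$ of $G_j$ of degree $b$ at $0$ is harmonic and vanishes on $\R$. Moreover,
\[
|\na^l(G_j-P_j)|\le C2^{j\eta}(1+|s|)^{b-l}\min\{1,2^{-j}(1+|s|)\}.
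\]
So $G_0+\sum_{j\ge1}(G_j-P_j)$ is a solution in $\cS^b$. Integrating the Cauchy--Riemann equations, we see also that every real function in $\cS^b(\R)$ is the boundary real part of a holomorphic function in $\cS^b$.

By subtracting a symmetric solution of $\Delta G=F$ with zero boundary values, we may assume $F=0$. We seek $G=\omega A+\bar B$ with $A$ and $B$ holomorphic. On $\R$ we have $|\omega|=1$ and $\re(\bar\omega\omega')=0$, so the boundary conditions become
\[
\re(A+\omega B)=g_1,\qquad\re(A'+\omega'B-\omega B')=g_2 .
\]
Given the first, the second is equivalent to $2\re(\omega B')=g_1'-g_2$. The right side is odd. Hence there is a holomorphic $H\in\cS^{a-1}$ with $2\re H=g_1'-g_2$ on $\R$ and with $\re H$ odd in $y$. Adding an imaginary constant, we arrange $H(i)=0$. Then $H/\omega$ is holomorphic, and it has a primitive $B\in\cS^a$. Choose $A\in\cS^a$ with $\re A=g_1-\re(\omega B)$ on $\R$. Finally, replace $G$ by $\frac12(G(s)+\overline{G(-\bar s)})$, which solves the same problem.
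\end{proof}

The second lemma is a Borel--Ritt theorem for harmonic functions. We write $|D|=(-\Delta)^{1/2}$.

\begin{lemma}\label{ritt}
For any sequences $a_j$ $(j\ge0)$ and $b_j$ $(j\ge1)$ in $C^\infty(\T^k,\C)$, there is $h\in C^\infty(\T^n,\C)$ with $\pa_y^jh=a_j$ and $\pa_y^{j-1}|D|h=b_j$ on $\{y=0\}$ for all $j$.
\end{lemma}

\begin{proof}
Call $(a_j,b_j)$ the data of order $j$. It suffices to realize, for each $J\ge1$, arbitrary data of order $J$ and zero data of lower order by a smooth $h_J$ with $\|h_J\|_{C^{J-1}}\le2^{-J}$. Indeed, starting from $h_0=a_0$, we can then correct one order at a time, and $\sum h_J$ converges in $C^\infty$.

For $\xi\in\Z^k$ and $M\in\mathbb N$ consider $e^{i\xi\cdot t}\sum_{|l|\le J}c_le^{iMly}$. Its data of order $j$, divided by $M^je^{i\xi\cdot t}$, are
\[
\sum_lc_l(il)^j\quad(0\le j\le J),\qquad\sum_lc_l(il)^{j-1}\big(l^2+|\xi|^2/M^2\big)^{1/2}\quad(1\le j\le J).
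\]
If $\xi=0$, these $2J+1$ numbers determine $\sum c_l$, and also $\sum_{l>0}c_ll^j$ and $\sum_{l<0}c_ll^j$ for $1\le j\le J$. By Vandermonde's determinant they determine all the $c_l$. The system is therefore uniformly invertible when $|\xi|/M$ is small.

Take $M=R(1+\sum_a|\xi_a|)$ with $R$ a large integer. The $\xi$-th Fourier mode of the required data is then realized with $|c_l|\le C_JM^{-J}(|\hat a_J(\xi)|+|\hat b_J(\xi)|)$. The sum over $\xi$ is smooth, and its $C^{J-1}$ norm is $O(1/R)$.
\end{proof}

\subsection{Proof of Proposition \ref{bubble}}
A function that is smooth off $Z$ will be called \emph{negligible} if each of its derivatives is $O(\varrho^M)$ near $Z$ for every $M$. Negligible functions extend smoothly across $Z$. They remain negligible after multiplication by a function each of whose derivatives is bounded by some power of $1/\varrho$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$.

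\textbf{Step 1} (Formal solution). We construct $V_j=\la^{2j}G_j(t,\zeta/\la)$ for $t\notin K$, with $G_0=\omega$, such that for all $j\ge1$
\begin{equation}\label{formal}
\Delta_\zeta V_j=-\Delta_tV_{j-1},\qquad\sum_{l=0}^j\bar V_lV_{j-l}=\im\sum_{l=0}^j\bar V_l\,\pa_zV_{j-l}=0\ \text{ on }\{z=0\}.
\end{equation}
Let $\mathcal P^a$ consist of the finite sums of products $c(t)G(s)$, where $G\in\cS^a$ is symmetric and $c$ is a real polynomial in derivatives of $\log\la$. We require $G_j\in\mathcal P^{2j-1}$ for $j\ge1$; note that $G_0-1\in\mathcal P^{-1}$.

The operator $y\pa_y+z\pa_z$ preserves $\cS^a$ and symmetry. So, by induction, $\Delta_tV_{j-1}=-\la^{2j-2}F(t,\zeta/\la)$ with $F\in\mathcal P^{2j-3}$. Then \eqref{formal} is the problem of Lemma \ref{jacobi} for $G_j$, with $a=2j-1$ and
\[
g_1=-\frac12\sum_{0<l<j}\re(\bar G_lG_{j-l}),\qquad g_2=-\sum_{0<l<j}\im(\bar G_l\,\pa_zG_{j-l}).
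\]
These have the required parities, and orders $2j-2$ and $2j-3$. We solve for each coefficient $c(t)$ separately. By \eqref{loglam},
\begin{equation}\label{Vj}
|\na^lV_j|\le C_{j,l}\,\la^{3/4}\varrho^{2j-1-l}\qquad(j\ge1,\ |\zeta|\le1).
\end{equation}
Thus $V_j$, extended by zero for $t\in K$, is smooth off $Z$. We also have $|\na^lV_0|\le C_l\varrho^{-l}$.

\textbf{Step 2} (Summation). The functions $\chi(\varrho/\delta)V_j$ satisfy \eqref{Vj} uniformly in $\delta\in(0,1]$. Choose $\delta_j\downarrow0$ so small that $|\na^l(\chi(\varrho/\delta_j)V_j)|\le2^{-j}\la^{3/4}\varrho^{2j-2-l}$ for $l\le j$. Define, on $\T^n\times[0,\infty)$,
\[
\widehat V=1+\chi(|\zeta|)(V_0-1)+\sum_{j\ge1}\chi(\varrho/\delta_j)V_j .
\]
The sum is locally finite off $Z$, and $\widehat V=1$ for $|\zeta|\ge1$. With $S_J=\sum_{j=0}^JV_j$, we have
\begin{equation}\label{asym}
|\na^l(\widehat V-S_J)|\le C_{J,l}\,\la^{3/4}\varrho^{2J+1-l}\qquad(J,l\ge0,\ |\zeta|\le1).
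\end{equation}
On the boundary, $|V_0|=1$ and $\im(\bar V_0\pa_zV_0)=0$. By \eqref{formal} and \eqref{Vj}, the $l$-th derivatives of $\Delta S_J$, and of the boundary values of $|S_J|^2-1$ and $\im(\bar S_J\pa_zS_J)$, are therefore $O(\varrho^{2J-3-l})$. As $J$ is arbitrary, the corresponding three quantities for $\widehat V$ are negligible.

\textbf{Step 3} (Harmonic correction). The function $\Delta\widehat V$ is smooth and compactly supported. Let $H$ be a bounded solution of $\Delta H=\Delta\widehat V$ that is smooth on $\T^n\times[0,\infty)$. By Lemma \ref{ritt}, after subtracting the Poisson extension of a smooth function we may assume that $\pa_y^jH=\pa_y^j\pa_zH=0$ on $\{\zeta=0\}$ for all $j$. Since $\pa_z^2H=\Delta\widehat V-\Delta_xH$, every derivative of $H$ on $\{\zeta=0\}$ is then a linear combination of derivatives of $\Delta\widehat V$ there. It is thus $O(\la^M)$ for all $M$. By Taylor's formula in $\zeta$, $H$ is negligible.

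Put $V=\widehat V-H$. It is bounded and harmonic, and (iii) follows from \eqref{asym}. On the boundary, $|v|^2-1$ and $\im(\bar v\pa_zV)$ are negligible. The map
\[
v_*=\frac{y-i\la\chi(|y|)}{y+i\la\chi(|y|)}
\]
is smooth from $\T^n\setminus Z$ to $\mathbb S^1$, and $|v-v_*|<\frac12$ on a neighborhood of $Z$ by (iii). Take a cutoff $\psi$ supported in that neighborhood and equal to $1$ near $Z$. Let $v_0$ be $\psi v+(1-\psi)v_*$ divided by its modulus. Near $Z$ we have $v_0=v/|v|$, so $v-v_0$ and $\tau$ are negligible. Hence so are $\tau v_0$ and
\[
f=\tau\im(\bar v_0\na v_0)+\pa_zV\cdot\na(v-v_0).
\]
This proves (i).

\textbf{Step 4} (The stress identity). Write $V=V_0+R-H$. For $|y|\le\pi$ and bounded $z$,
\[
|\na_\zeta V_0|^2=\frac{8\la^2}{|\zeta+i\la|^4}\le\frac{8\la^2}{\varrho^4},\qquad|\na_tV_0|\le\frac{C\la^{3/4}}\varrho,\qquad|\na R|\le C\la^{3/4}.
\]
Also $\na V$ decays exponentially as $z\to\infty$, since $V$ is bounded, periodic and harmonic. So $V$ has finite energy.

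Let $\Psi$ be admissible and $\chi_\ep(t)=\chi(\la(t)/\ep)$. Since $K$ is null, $\chi_\ep\to0$ almost everywhere. The identity in (ii) holds for $(1-\chi_\ep)\Psi$, by integration by parts and $\dv T[V]=0$. By dominated convergence, it remains to show that
\[
\int_{\T^k}\na\chi_\ep\cdot A\,dt\to0,\qquad\text{where }A_a(t)=\iint\sum_bT[V]_{ab}\Psi_b\,dy\,dz\quad(1\le a\le k).
\]
For $a\le k$,
\[
T[V]_{ab}=|\na_\zeta V_0|^2\delta_{ab}+T[H]_{ab}+O\big(|\na_tV_0||\na V_0|+|\na V_0|+|\na R|\big).
\]
For $t\notin K$, the error term has integral $O(\la^{3/4})$ over bounded sets of $(y,z)$. Moreover, $\iint|\na_\zeta V_0|^2\Psi_a\,dy\,dz=2\pi\Psi_a(t,0,0)+O(\la)$. Hence $A=A^0+O(\la^{3/4})$ off $K$, with $A^0$ smooth on $\T^k$. On the support of $\na\chi_\ep$ we have $\la\le\ep$ and $|\na\chi_\ep|\le C\ep^{-1/4}$. Therefore
\[
\int\na\chi_\ep\cdot A\,dt=-\int\chi_\ep\dv A^0\,dt+O(\ep^{1/2})\to0 .
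\]
Finally, take $\Psi=\chi(z/M)e_a$ with $a\le n$, and let $M\to\infty$. This gives $\int f=0$. \qed

\section{Proof of the main results}\label{s5}

\subsection{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:vol}}
\begin{proof}[Proof of Theorem \ref{thm:A}]
For $x\in D_1$ and $p>0$ put
\[
F_p(x)=1+\sum_{j\ge2,\ \Theta(x,r_j)>\ep_0}r_j^{-1}\beta(x,r_j)^p .
\]
If $\Theta(x,r_j)>\ep_0$, then $\bar\mu(D_{r_j}(x))\ge\ep_0r_j^k$. By \eqref{basic}, the $j$-th term is then at most $Cr_j^{-n}\int_{D_{r_j}(x)}\beta(\cdot,r_{j-1})^p\,d\bar\mu$. Fubini's theorem and Theorem \ref{dini} give
\begin{equation}\label{Fp}
\int_{D_1}F_p\,dx\le C(n,N,\Lambda,p).
\end{equation}

Let $x\in D_1\setminus\sing(u)$, and let $J$ be the least integer $J\ge2$ with $\Theta(x,r_J)\le\ep_0$. Since $\beta(x,r_J)\le C\beta(x,r_{J-1})$, we have $\sum_{j=0}^Jr_j^{-1}\beta(x,r_j)^p\le CF_p(x)$. The estimate
\[
|\na^mU(x,z)|\le C_mr_j^{-m}\beta(x,r_j)
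\]
holds for $j<J$ and $r_j/8\le z\le r_j/4$ by \eqref{interior}. It holds for $j=J$ and $0\le z\le r_J/4$ by Lemma \ref{linear}. For $z\ge\frac14$, $\na^mU$ is bounded. Consequently
\[
\sup_{z>0}|\na^mU(x,z)|^{1/m}\le CF_{1/m}(x),\qquad\int_0^1|\na^mU(x,z)|^{2/m}dz\le CF_{2/m}(x),
\]
and \eqref{Fp} gives the main estimate. The case $m=2$ bounds $U$ in $W^{2,1}(B_1^+)$, and the trace theorem then bounds $u$ in $W^{1,1}(D_1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
With $x$ and $J$ as above, $\beta(x,r)\le CrF_1(x)$ for all $r\le1$. This follows from \eqref{basic} if $r\ge r_J/4$, and from Lemma \ref{linear} and \eqref{basic} otherwise. Suppose that $r\le\frac13$ and $|x-x'|<2r$ for some $x'\in S^{n-1}_{\ep,r}(u)$. Constants are $n$-symmetric, so \eqref{poinc} gives
\[
\ep^{1/2}\le C\beta(x',r)\le C\beta(x,3r)\le CrF_1(x).
\]
Thus $v_\ep(r)\le r^{-1}\Vol(\{F_1\ge c\,\ep^{1/2}/r\})$. For $r\le\frac13$, both bounds now follow from \eqref{Fp}, by Chebyshev's inequality and the layer cake formula. The range $r>\frac13$ contributes at most a constant, and nothing if $\ep>(\operatorname{diam}N)^2$.

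For $u=e^{ix_1}$ and $N=\mathbb S^1$, we have $u^e=e^{ix_1-z}$. Hence $D_1\subset S^{n-1}_{\ep,r}(u)$ when $C\ep^{1/2}\le r<1$, which shows that the power of $\ep$ is optimal.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Apply Proposition \ref{bubble} to $\frac13K$, regarded as a subset of $\T^k$. We shall construct a periodic stationary map $u$ on $\R^n$ whose singular set is the lift of $Z$. Since $D_{8/3}\subset(-\pi,\pi)^n$, the required map is then $u(\cdot/3)$.

\textbf{Step 1} (Cancelling $f$). For $\phi:\T^n\to\R^n$ and $M>0$, define $w:\R^n/4\pi\Z^n\to\C^n$ by $w_a=Me^{i(x_a/2+\phi_a)}$. Then $|D|w\cdot\na w=M^2\mathcal F(\phi)$, where
\[
\mathcal F(\phi)=\sum_{a=1}^n\im\big(e^{-i\phi_a}\,|D+\tfrac12e_a|\,e^{i\phi_a}\big)\big(\tfrac12e_a+\na\phi_a\big)
\]
and $|D+\frac12e_a|$ is the multiplier with symbol $|\xi+\frac12e_a|$. The field $\mathcal F(\phi)$ is $2\pi$-periodic. It has mean zero because each $|D|\pa_b$ is skew-adjoint. So, for $s=n+2$, $\mathcal F$ is a smooth map between the mean zero subspaces of $H^{s+1}(\T^n,\R^n)$ and $H^s(\T^n,\R^n)$, and $\mathcal F(0)=0$. Its differential at $0$ is diagonal, with symbols
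\[
\tfrac14\big(|\xi+\tfrac12e_a|+|\xi-\tfrac12e_a|-1\big)\in\big[\tfrac14|\xi|,\tfrac12|\xi|\big]\qquad(\xi\in\Z^n\setminus\{0\}).
\]
Since $\int f=0$, the inverse function theorem gives, for large $M$, a solution of $\mathcal F(\phi)=M^{-2}f$ with $\|\phi\|_{H^{s+1}}\le CM^{-2}$.

The local inverse commutes with translations, and the translates of $f$ depend smoothly on the translation vector, with values in $H^s$. The same is then true of $\phi$, so $\phi$ is smooth. With $W=w^e$, we have $\pa_zW\cdot\na w=-f$ on $\R^n$. Integrating by parts and using Proposition \ref{bubble}(ii), we conclude that $U=(V,W)$ satisfies \eqref{stat}.

\textbf{Step 2} (The target). Put $\nu=\pa_zW/|\pa_zW|^2$ on $\R^n$. As $M\to\infty$, $w/M\to w_*:=(e^{ix_a/2})_a$ and $\pa_zW/M\to-\frac12w_*$ in $C^1$. In particular $\|\nu\|_{C^1}\le C/M$. For $q\in\mathbb S^1$ and $x\in\R^n/4\pi\Z^n$ define
\[
\Xi(q,x)=\Big(q+(v-v_0)(x),\ \ w(x)-\big(q\cdot i\tau(x)v_0(x)\big)\,\nu(x)\Big)\in\C\times\C^n .
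\]
This map is smooth by Proposition \ref{bubble}(i). After division of its second entry by $M$, it converges in $C^1$ to the embedding $(q+v-v_0,w_*)$. Fix $M$ so large that $\Xi$ is an embedding, and let $N$ be its image.

Let $u=(v,w)$. Off $Z$ we have $u(x)=\Xi(v_0(x),x)\in N$. The space $T_{u(x)}N$ is spanned by the vectors $\pa_au$ and by the derivative of $\Xi$ along $\mathbb S^1$, which is $(iv_0,-\tau\nu)$. Now
\[
\pa_zU\cdot\pa_au=f_a-f_a=0,\qquad\pa_zU\cdot(iv_0,-\tau\nu)=\tau-\tau=0 .
\]
So $\pa_zU\perp T_uN$ off $Z$. The set $Z$ lies in a plane of codimension two in $\R^{n+1}$, and hence has zero $H^1$ capacity. Cutting off near $Z$ shows that $U\in H^1$ up to the boundary, locally, and that \eqref{weak} holds. As $U$ is bounded and harmonic, $U=u^e$. Moreover $u\in H^{1/2}_{\rm loc}\cap L^\infty$, so $u\in\widehat H^{1/2}(\Omega,N)$ for every bounded $\Omega$. Thus $u$ is a stationary $1/2$-harmonic map.

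\textbf{Step 3} (The singularities). Let $x_0=(t_0,0)\in Z$. By Proposition \ref{bubble}(iii), $v(t,0)\to-1$ as $t\to t_0$ within the dense set $\{\la>0\}$, whereas $v(t_0,y)\to1$ as $y\to0$. This proves (1). Since $\la(t)=O(|t-t_0|^2)$, we have $u(x_0+rx)\to(1,w(x_0))$ as $r\to0$ whenever $x_n\ne0$. This proves (2).

Finally, (iii) gives $|\pa_y^mV|\ge c_m\la^{-m}$ for $|\zeta|\le\la$, when $\la>0$ is small. So, for $q>1/m$, the integrals of $|\na^mu|^q$ and of $|\na^mU|^{2q}$ near $x_0$ are bounded below by multiples of $\int\la^{1-mq}dt$ and $\int\la^{2-2mq}dt$, taken near $t_0$. Both diverge, because $\la$ vanishes to infinite order at $t_0$. This proves (3). \qed

\subsection{Proof of Theorem \ref{thm:C}}
At $\HH^k$-almost every $x\in\Sigma$, the limit measure in \eqref{defect} has the tangent measure $\vartheta\HH^k|_L$, where $\vartheta=\vartheta(x)$ and $L=T_x\Sigma$. By rescaling and a diagonal argument, we obtain stationary maps $U_i$ that satisfy \eqref{bound} with a uniform constant, and for which $\mu_i\rightharpoonup\vartheta\HH^k|_L$ with $L=\{\rho=0\}$. By Lemma \ref{linear} and interior estimates, $\na U_i\to0$ locally uniformly off $L$. By the first inequality in \eqref{tilt}, $\int_\cC|\na_tU_i|^2\to0$.

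\textbf{Step 1} (Choice of a slice). Fix $\chi(\rho)$ as in Step 3 of the proof of Lemma \ref{decay}, and let $e_i(t)=\iint\chi|\na U_i|^2dy\,dz$. Testing \eqref{stat} with $\chi\xi(t)$ shows that $\na e_i=\dv A_i+B_i$ on $\{|t|<\frac14\}$, with $A_i,B_i\to0$ in $L^1$. By Allard's strong constancy lemma \cite{A86}, nonnegative functions that are bounded in $L^1$ and have this property subconverge in $L^1_{\rm loc}$ to a constant. Hence $e_i\to\vartheta$ in $L^1_{\rm loc}$.

Put $M_i(x)=\sup_{z>0}|\na U_i(x,z)|$. By Theorem \ref{thm:A} with $m=1$ and the weak type inequality for the maximal function, there are $|t_i|<\frac18$ with
\[
e_i(t_i)\to\vartheta,\qquad\int_{|y|<1/4}M_i(t_i,y)\,dy\le C,\qquad\sup_{r<1/8}r^{-k}\int_{\cC\cap\{|t-t_i|<r\}}|\na_tU_i|^2\to0 .
\]
Let $G_i(\delta)$ be the set of $(y,z)$ with $\rho<\frac14$ and $z|\na U_i(t_i,y,z)|\ge\delta$. Since $\int_0^\infty\min(\delta/z,M)^2dz=2\delta M$,
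\begin{equation}\label{neck}
e_i(t_i)\le C\delta+\iint_{G_i(\delta)}|\na U_i(t_i,y,z)|^2dy\,dz .
\end{equation}

\textbf{Step 2} (Extraction of bubbles). Suppose that $(y_i,z_i)\in G_i(\delta)$ for a fixed $\delta>0$. Then $(y_i,z_i)\to0$. A subsequence of $U_i((t_i,y_i,0)+z_i\,\cdot)$ converges smoothly in the open half space, and weakly in $H^1_{\rm loc}$ up to the boundary. The limit is nonconstant and independent of $t$. As recalled before \eqref{defect}, it is the extension of a weakly $1/2$-harmonic map. This map $\omega$ depends on one variable, so it is smooth \cite{DR2,MS}. Moreover $\int_{\R^2_+}|\na\omega^e|^2\ge c(n,N)$, since otherwise Theorem \ref{epsreg} would apply on arbitrarily large balls and $\omega$ would be constant.

Give the $(y,z)$ half plane its hyperbolic metric. Choose such sequences one after another, allowing any $\delta>0$ and passing to subsequences, so that their mutual hyperbolic distances tend to infinity. Hyperbolic discs of any fixed radius around them are eventually disjoint. So the energies of the bubbles $\omega_l$ add up to at most $\lim e_i(t_i)=\vartheta$, and the process stops after finitely many steps.

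When it stops, for each $\delta$ the sets $G_i(\delta)$, with $i$ large, lie within a bounded hyperbolic distance of the chosen points. Otherwise a further sequence could be chosen. Hence \eqref{neck} gives $\vartheta\le C\delta+\sum_l\int_{\R^2_+}|\na\omega_l^e|^2$. Letting $\delta\to0$ completes the proof. \qed

\end{document}
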